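\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\DeclareMathOperator{\tb}{tb}
\DeclareMathOperator{\rot}{rot}
\newcommand{\std}{\mathrm{std}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\HF}{HF^+}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fw}{\mathfrak{w}}

\begin{document}

\title{Rigidity of stabilized Legendrian knots in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In high dimensions, one stabilization of a Legendrian suffices for the $h$-principles of Murphy and Eliashberg--Murphy. We show that in symplectic dimension four no fixed number of stabilizations can play this role. For all $k$ and $n$ we find $n$ Legendrian knots in the standard 3-sphere which have the same knot type and classical invariants, are stabilized $k$ times with each sign, and admit no Lagrangian concordance from any one to any other. We also find contractible Weinstein domains which embed formally, but not symplectically, in $\R^4$, although their only 2-handle is attached along a knot with $k$ stabilizations of one sign and arbitrarily many of the other.
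\end{abstract}

\maketitle

\section{Introduction and statement of results}\label{sec:intro}

Adding a zigzag to a Legendrian submanifold tends to turn geometric questions about it into topological ones. In high dimensions this is a theorem. There a connected stabilized Legendrian is \emph{loose}, and a Weinstein domain whose critical handles are attached along a loose link is called \emph{flexible}.

\begin{theorem}[{\cite{Mu,EM}}]\label{thm:high}
Let $m\geq 3$.
\begin{enumerate}
\item Formally isotopic loose Legendrians in a contact $(2m-1)$-manifold are Legendrian isotopic.
\item A flexible Weinstein domain of dimension $2m$ which has a formal symplectic embedding in $\R^{2m}$ has a symplectic embedding in $\R^{2m}$.
\end{enumerate}
\end{theorem}

Here a \emph{formal} symplectic embedding is a smooth embedding whose differential is homotopic, through bundle isomorphisms, to a symplectic one. Part (2) is deduced from the $h$-principle for Lagrangian caps, which produces Lagrangian cobordisms whenever the negative end is loose.

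An oriented Legendrian knot in a contact 3-manifold has two stabilizations $S_+$ and $S_-$. Each lowers $\tb$ by one, and they change $\rot$ by $+1$ and $-1$ respectively. We call a knot \emph{$k$-stabilized} if it has the form $S_+^kS_-^k(L)$. Fuchs and Tabachnikov \cite{FT} proved that smoothly isotopic Legendrian knots with equal classical invariants become Legendrian isotopic after enough stabilizations of both signs. Etnyre and Honda \cite{EH} showed that the number required is unbounded.

Lagrangian surfaces in a 4-manifold have much more room than Legendrian isotopies do, and a good deal of flexibility has been found for them. Lin \cite{Lin} constructed exact Lagrangian caps for sufficiently stabilized knots, and Dimitroglou Rizell proved the following.

\begin{theorem}[{\cite[Theorem 1.1]{DR24}}]\label{thm:DR}
Let $\Lambda_-$ and $\Lambda_+$ be Legendrian knots joined by a totally real concordance in the symplectization of a contact 3-manifold. For $k$ sufficiently large, this concordance is approximated by a Lagrangian concordance from $S_+^kS_-^k(\Lambda_-)$ to $S_+^kS_-^k(\Lambda_+)$.
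\end{theorem}

These concordances can go where no Legendrian isotopy can, for instance from a nontrivial knot to an unknot \cite{DRG}. Theorem~\ref{thm:DR} gives no estimate for $k$. Guadagni \cite{Gu} has shown that five stabilizations in all are enough in one basic example, and asks how many are needed.

This leaves open whether the four-dimensional analogues of Theorem~\ref{thm:high} hold for $k$-stabilized knots, for $k=1$ or for some larger universal $k$, once Legendrian isotopy is weakened to Lagrangian concordance. We show that both fail for every $k$.

\subsection{Lagrangian concordance}

A \emph{Lagrangian concordance} from $\Lambda_-$ to $\Lambda_+$ is a properly embedded Lagrangian cylinder in the symplectization of $(S^3,\xi_{\std})$ which agrees with $\R\times\Lambda_\pm$ near the positive and negative end, respectively.

\begin{theorem}\label{thm:concordance}
For all $k,n\geq 1$ there are oriented Legendrian knots $\Lambda_1,\ldots,\Lambda_n$ in $(S^3,\xi_{\std})$ such that:
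\begin{itemize}
\item they have the same oriented knot type, Thurston--Bennequin number and rotation number;
\item each is $k$-stabilized;
\item for $i\neq j$ there is no Lagrangian concordance from $\Lambda_i$ to $\Lambda_j$.
\end{itemize}
\end{theorem}

\begin{remark}
The knots $\Lambda_i$ are formally Legendrian isotopic, so they are joined by formal Lagrangian concordances which are smoothly trivial. The theorem excludes Lagrangian concordances of every smooth type, and does not assume regularity or decomposability. By \cite{FT}, the knots must depend on $k$.
\end{remark}

Knot Floer homology has been used to obstruct Lagrangian concordances by Baldwin--Sivek \cite{BS} and, in the regular or decomposable case, by Golla--Juh\'asz \cite{GJ} and Baldwin--Lidman--Wong \cite{BLW}. The hat invariants used there vanish on 1-stabilized knots, and so does Legendrian contact homology. We know of no example in the literature of the phenomenon in Theorem~\ref{thm:concordance}, even for $k=1$ and $n=2$.

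\subsection{Symplectic embeddings of contractible domains}

Let $(S^1\times S^2,\xi_0)$ be the boundary of the Weinstein domain $S^1\times B^3$. For a Legendrian knot $L$ which generates $H_1(S^1\times S^2)$, let $W(L)$ be the result of attaching a Weinstein 2-handle along $L$. Its boundary, a contact homology sphere, is denoted by $Y(L)$.

The domain $W(L)$ is contractible, and its double is $S^4$ by Mazur's argument \cite{Ma}. So it has an orientation-preserving embedding in $\R^4$. By contractibility, any such embedding is formally symplectic.

\begin{theorem}\label{thm:embedding}
For every $k\geq 1$ there is a Legendrian knot $P\subset(S^1\times S^2,\xi_0)$, generating first homology, with the following property. If $\min(a,b)\leq k$, then there is no strong symplectic cobordism from $Y(S_+^aS_-^b(P))$ to $(S^3,\xi_{\std})$. In particular, no Liouville deformation of $W(S_+^aS_-^b(P))$ embeds symplectically in $\R^4$.
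\end{theorem}

\begin{remark}
It is the Lagrangian cap that is missing. However $S^1\times B^3$ is symplectically embedded in $\R^4$, the knot $S_+^aS_-^b(P)$ bounds no Lagrangian disk in the exterior which is cylindrical near its boundary. Indeed, a neighborhood of such a disk would supply the 2-handle, as in the proof of Lemma~\ref{lem:cobordism}. We make no claim about caps of positive genus, such as those of \cite{Lin}.
\end{remark}

\subsection{Contact invariants of stabilized surgeries}

Both theorems come from one statement about the Ozsv\'ath--Szab\'o contact invariant $c^+(\xi)\in\HF(-Y)$. We work over $\mathbb{F}_2$ and write
\[
\T(Y)=\bigcap_{d\geq 0}U^d\cdot\HF(Y).
\]

\begin{definition}
A closed contact 3-manifold $(Y,\xi)$ is \emph{divisible} if $c^+(\xi)\in\T(-Y)$.
\end{definition}

For example, $(S^3,\xi_{\std})$ is divisible. Divisibility is the obstruction to planarity of Ozsv\'ath--Stipsicz--Szab\'o \cite{OSS}. Its use for contact type hypersurfaces in $\R^4$ goes back to Mark--Tosun \cite{MT22}.

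\begin{theorem}\label{thm:floer}
For every $k\geq 1$ there is an oriented Legendrian knot $P\subset(S^1\times S^2,\xi_0)$, generating first homology, such that the set
\[
N=\{(a,b)\in\N^2 : Y(S_+^aS_-^b(P))\text{ is not divisible}\},\qquad \N=\{0,1,2,\ldots\},
\]
has the following properties:
\begin{enumerate}
\item if $(a,b)\in N$, then $(b,a)\in N$;
\item if $(a,b)\in N$, $0\leq a'\leq a$ and $0\leq b'\leq b$, then $(a',b')\in N$;
\item $(a,b)\in N$ whenever $\min(a,b)\leq k$;
\item $N\neq\N^2$.
\end{enumerate}
\end{theorem}

A standard way to prove that a contact manifold is not divisible is to exhibit a filling with $b_2^+>0$. Our manifolds have no exact filling of this kind.

\begin{corollary}
If $1\leq\min(a,b)\leq k$, then every exact filling of $Y(S_+^aS_-^b(P))$ is contractible, but $Y(S_+^aS_-^b(P))$ is not planar.
\end{corollary}

\begin{proof}
By Menke's theorem \cite[Theorem 1.3]{Me}, every exact filling of the Legendrian surgery on a 1-stabilized knot is obtained by attaching the corresponding 2-handle to an exact filling of the original manifold. The only exact filling of $(S^1\times S^2,\xi_0)$ is $S^1\times B^3$. On the other hand, planar contact manifolds are divisible \cite{OSS}.
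\end{proof}

The proof of Theorem~\ref{thm:floer} has two main steps. We first find one point of $N$ far from both axes. For this we adapt the argument by which Akbulut--Matveyev \cite{AM} and Akbulut--Karakurt \cite{AK} detect corks; the idea of raising $\tb$ by inserting clasps also appears in \cite{AY}. We then show that if $Y(L)$ is not divisible, then at least one of $Y(S_+(L))$ and $Y(S_-(L))$ is not divisible. The converse implication is due to Baldwin \cite{Ba}.

\section{Proofs}

\subsection{Background on Heegaard Floer homology}

For a cobordism $Z$ with spin$^c$ structure $\ft$ we write $F_{Z,\ft}$ for the induced map on $\HF$. These maps commute with $U$, so they preserve $\T$. A cobordism from $Y$ to $Y'$, turned upside down, is a cobordism from $-Y'$ to $-Y$. When two cobordisms are glued along a rational homology sphere, compatible spin$^c$ structures glue uniquely and the maps compose \cite{OS06}. We use the following known results.

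\begin{enumerate}
\item[(F1)] Let $(Y',\xi')$ be obtained from $(Y,\xi)$ by Legendrian surgery, and let $A\colon -Y'\to -Y$ be the Weinstein cobordism turned upside down. Then $F_{A,\ft}(c^+(\xi'))$ equals $c^+(\xi)$ if $\ft$ is the canonical spin$^c$ structure, and is zero otherwise. Stein fillable contact structures have $c^+\neq 0$. See \cite[Section 2]{Gh} and \cite{HT}.

\item[(F2)] Reversing the coorientation of $\xi$ changes $c^+(\xi)$ by the conjugation isomorphism \cite[Section 2]{Gh}. So it does not affect divisibility.

\item[(F3)] If there is a strong symplectic cobordism with concave end $(Y_-,\xi_-)$ and divisible convex end $(Y_+,\xi_+)$, then $(Y_-,\xi_-)$ is divisible. Indeed, by Echeverria \cite[Theorem 1]{Ec}, the induced $U$-equivariant map in monopole Floer homology sends the contact class of $\xi_+$ to that of $\xi_-$. The isomorphisms of Taubes \cite{Ta} and Colin--Ghiggini--Honda \cite{CGH} between the Floer theories respect $U$ and the contact class.

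\item[(F4)] If $Y$ bounds an integer homology ball $B$, then the map $F_B\colon\HF(-Y)\to\HF(-S^3)$ of the punctured ball is injective on $\T(-Y)$. This holds because $d(Y)=0$ and the map on $HF^\infty$ is an isomorphism of degree zero \cite[Section 9]{OS03}.

\item[(F5)] Let $K$ be an oriented Legendrian knot in a contact homology sphere $(Y,\xi)$, with $\tb(K)\neq -2$. Let $Y'$ be the result of smooth $(\tb(K)+2)$-surgery on $K$. It carries two contact structures $\xi_\pm$, obtained by contact $(+1)$-surgery on $K$ and Legendrian surgery on $S_\pm$ of a push-off of $K$. Let $C\colon -Y\to -Y'$ be the 2-handle cobordism, and let $S$ generate $H_2(C)$. Then there are spin$^c$ structures $\ft_\pm$ on $C$ with
\[
F_{C,\ft_\pm}(c^+(\xi))=c^+(\xi_\pm),\qquad |\langle c_1(\ft_\pm),S\rangle|=|\rot(K)\mp 1|.
\]
This is \cite[Theorem 1.1]{MT18} for contact coefficient $2$, applied to both orientations of $K$ and pushed forward from $\widehat{HF}$ to $\HF$.
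\end{enumerate}

We also need the adjunction inequality of \cite{OS06} in the following form.

\begin{lemma}\label{lem:adjunction}
Let $Z$ be a cobordism between rational homology spheres. Let $\Sigma\subset Z$ be a closed oriented surface of genus $g\geq 1$ with $\Sigma\cdot\Sigma\geq 0$. If
\[
|\langle c_1(\ft),\Sigma\rangle|+\Sigma\cdot\Sigma>2g-2,
\]
then $F_{Z,\ft}=0$.
\end{lemma}

\begin{proof}
By the blow-up formula we may assume that $\Sigma\cdot\Sigma=0$. Join a neighborhood of $\Sigma$ to the incoming end $Y_1$ by an arc. This splits $Z$ along $Y_1\#(S^1\times\Sigma)$, whose Floer homology vanishes in the restriction of $\ft$ \cite[Theorem 7.1]{OS04a}. The composition law gives $\sum_j F_{Z,\ft+j\,\mathrm{PD}[\Sigma]}=0$. Since $\langle c_1(\ft),\Sigma\rangle\neq 0$, the summands have distinct degrees, and so each of them vanishes.
\end{proof}

The next lemma says that surgery on a very heavily stabilized knot has no effect on divisibility.

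\begin{lemma}\label{lem:large}
Let $K$ be an oriented Legendrian knot in a contact homology sphere $(Y,\xi)$. For all sufficiently large $\min(p,q)$, the Legendrian surgery on $S_+^pS_-^q(K)$ is divisible if and only if $(Y,\xi)$ is divisible.
\end{lemma}

\begin{proof}
Call the surgered manifold $(Y',\xi')$, and put $m=1-\tb(K)+p+q$. Then $-Y'$ is $m$-surgery on $K\subset -Y$. Let $A\colon -Y'\to -Y$ be as in (F1), with canonical spin$^c$ structure $\ft$. By \cite[Proposition 2.3]{Go}, $c_1(\ft)$ takes the value $-|\rot(K)+p-q|$ on a suitable generator of $H_2(A)$. Write this value as $2s-m$. Then
\[
m\geq 2s\geq 1-\tb(K)-|\rot(K)|+2\min(p,q).
\]
For $m$ large, the large surgery theorem \cite[Theorem 4.4]{OS04b}, \cite[Theorem 2.3]{OS08} identifies $F_{A,\ft}$ with the map on homology induced by $v_s\colon A_s^+\to B^+$. This map is an isomorphism once $s$ is at least the Seifert genus of $K$. So for $\min(p,q)$ large, $F_{A,\ft}$ is a $U$-equivariant isomorphism from the spin$^c$ summand of $\HF(-Y')$ containing $c^+(\xi')$ onto $\HF(-Y)$. By (F1) it takes $c^+(\xi')$ to $c^+(\xi)$.
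\end{proof}

\subsection{Contact invariants of stabilized surgeries}

In this section we prove Theorem~\ref{thm:floer}.

\subsubsection{The effect of one stabilization}

Let $L\subset(S^1\times S^2,\xi_0)$ be an oriented Legendrian knot generating first homology, and write $Y(L)=(Y,\xi)$. Let $L^*\subset Y$ be the image of a Legendrian push-off of $L$.

Contact $(+1)$-surgery on $L^*$ cancels the surgery on $L$ \cite{DG}, and so yields $S^1\times S^2$. Hence $\tb(L^*)=-1$. The cancellation also shows that the two contact manifolds which (F5) associates to $L^*$ are
\[
(Y',\xi_\pm)=Y(S_\pm(L)).
\]
Let $C\colon -Y\to -Y'$ be the corresponding cobordism. It is the trace of $(+1)$-surgery with its orientation reversed, so the generator $S$ of $H_2(C)$ has $S\cdot S=-1$. Spin$^c$ structures $\ft$ on $C$ are determined by the odd integer $\langle c_1(\ft),S\rangle$.

\begin{lemma}\label{lem:sum}
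$\sum_{\ft}F_{C,\ft}(c^+(\xi))=c^+(\xi_+)+c^+(\xi_-)$.
\end{lemma}

\begin{proof}
We first show that at most two terms of the sum are nonzero. Let $T$ be the Legendrian $(2,5)$ torus knot with $\tb(T)=3$, and form the Legendrian connected sum $L^*\#T\subset Y$. It has $\tb=3$. Let $(Y_T,\xi_T)$ be the Legendrian surgery on it, a rational homology sphere, and let $A_T\colon -Y_T\to -Y$ be as in (F1).

In $A_T\cup C$, join the cores of the two handles by the standard genus two cobordism from $L^*$ to $L^*\#T$ in a collar of $Y$. This gives a closed surface $\Sigma$ of genus two. Its class is $\pm S+S_T$, where $S_T$ generates $H_2(A_T)$ and has square $2$. So $\Sigma\cdot\Sigma=1$.

Suppose that $F_{C,\ft}(c^+(\xi))\neq 0$. By (F1), the union of $\ft$ with the canonical spin$^c$ structure of $A_T$ induces a nonzero map. By Lemma~\ref{lem:adjunction}, its first Chern class takes the value $\pm1$ on $\Sigma$, this value being odd. This leaves two possibilities for $\ft$.

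The classes $c^+(\xi_\pm)$ are nonzero by (F1). So it remains to realize them by two \emph{different} spin$^c$ structures on $C$. The statement (F5) determines these structures only up to conjugation, and we separate them by an auxiliary surgery.

Choose a Legendrian knot $J\subset Y$, disjoint from the surgery region around $L^*$, with $\tb(J)=0$ and linking number one with $L^*$. For example, take the connected sum of a standard meridian of $L^*$ with a right-handed trefoil having $\tb=0$. Let a subscript $J$ denote Legendrian surgery on $J$. Then $Y_J$ is a homology sphere, in which $\tb(L^*)=0$. Since $\tb+\rot$ is odd, the rotation number of $L^*$ in $Y_J$ is nonzero. So (F5) gives two distinct spin$^c$ structures $\fu_\pm$ on $C_J\colon -Y_J\to -Y'_J$ with
\[
F_{C_J,\fu_\pm}(c^+(\xi_J))=c^+((\xi_\pm)_J).
\]

Let $A\colon -Y_J\to -Y$ and $A'\colon -Y'_J\to -Y'$ be as in (F1). Handles attached along disjoint knots commute, so $C_J\cup A'=A\cup C$. On this cobordism let $\fw_\pm$ be the union of $\fu_\pm$ with the canonical spin$^c$ structure which $A'$ has as a Weinstein cobordism on $\xi_\pm$. Put $\ft_\pm=\fw_\pm|_C$. Computing the map of $\fw_\pm$ in both ways gives
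\[
F_{C,\ft_\pm}\bigl(F_{A,\fw_\pm|_A}(c^+(\xi_J))\bigr)=c^+(\xi_\pm)\neq 0.
\]
By (F1), both $\fw_+|_A$ and $\fw_-|_A$ are canonical, and $F_{C,\ft_\pm}(c^+(\xi))=c^+(\xi_\pm)$. Since $\fw_+$ and $\fw_-$ are distinct and agree on $A$, we have $\ft_+\neq\ft_-$.
\end{proof}

\begin{proposition}\label{prop:branch}
$Y(L)$ is divisible if and only if both $Y(S_+(L))$ and $Y(S_-(L))$ are divisible.
\end{proposition}

\begin{proof}
The forward implication follows from (F5). For the converse, we use the surgery exact triangle of $L\subset -(S^1\times S^2)$ \cite[Section 9]{OS04a}:
\[
\HF(-S^1\times S^2)\longrightarrow\HF(-Y)\xrightarrow{\;F\;}\HF(-Y')\xrightarrow{\;G\;}\HF(-S^1\times S^2).
\]
The terms come in this order because stabilization lowers the surgery framing by one, and so raises it by one after the orientation is reversed. Here $F=\sum_\ft F_{C,\ft}$, and $G$ is the corresponding sum for the 2-handle of $W(S_+(L))$, turned upside down.

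The group $\HF(S^1\times S^2)$ is supported in the torsion spin$^c$ structure. This structure extends uniquely over the 2-handle, because $L$ generates first homology. So $G$ consists of a single term. Following it by the map of the punctured $S^1\times B^3$ gives the map of the punctured $W(S_+(L))$. By (F4), $G$ is injective on $\T(-Y')$.

Now suppose that $c^+(\xi_+)$ and $c^+(\xi_-)$ lie in $\T(-Y')$. By Lemma~\ref{lem:sum} and exactness,
\[
F(c^+(\xi))\in\T(-Y')\cap\ker G=0.
\]
So $c^+(\xi)$ is in the image of $\HF(-S^1\times S^2)$. On that group $U$ is surjective, and therefore $c^+(\xi)\in\T(-Y)$.
\end{proof}

\subsubsection{The knot $P$}

Let $\theta\in\R/2\pi\mathbb{Z}$ be the coordinate on $S^1$. Let $x\in[-1,1]$ and $\varphi\in\R/2\pi\mathbb{Z}$ be the height and longitude on $S^2$. Regarding $S^1\times S^2$ as a hypersurface in $T^*S^1\times\mathbb{C}$, we have
\[
\xi_0=\ker\bigl(2x\,d\theta+(1-x^2)\,d\varphi\bigr).
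\]
Away from the poles this is $\ker(d\varphi-y\,d\theta)$, where $y=-2x/(1-x^2)$. So Legendrian links there are described by fronts in the $(\theta,\varphi)$-torus. Let $\ell_z$ be the Legendrian circle $\{x=0,\ \varphi=z\}$, oriented by $\theta$. The map
\[
\iota(\theta,x,\varphi)=(\theta+\pi,-x,-\varphi)
\]
is a free involution which preserves $\xi_0$ and reverses its coorientation. It acts trivially on $H_1$. It turns fronts upside down, and so exchanges positive and negative stabilizations.

We also view $S^1\times S^2$ as $0$-surgery on an unknot $c\subset S^3$. To be precise, let $D\subset S^2$ be the complement of a very small disk around one pole. We identify $S^1\times D$ with the exterior of $c$, preserving orientation, so that any finite set of circles $S^1\times\{\mathrm{pt}\}$ is an unlink. A Legendrian link in $S^1\times D$ is then also a smooth link in $S^3$, and we measure its $\tb$ against the Seifert framing in $S^3$. For a front in a horizontal annulus, $\tb$ is the writhe minus half the number of cusps.

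The \emph{Legendrian Whitehead double} of $\ell_z$ is made from two nearby parallel copies of $\ell_z$, oppositely oriented, by replacing a pair of parallel segments with two interlocking cusps. Its front has two cusps and two positive crossings, so it has $\tb=1$. It is null-homologous in $S^1\times S^2$. In $S^3$ it is the untwisted Whitehead double of an unknot, and hence an unknot.

Fix $k\geq 1$. Let $Q_1,\ldots,Q_k$ be such doubles, with fronts in disjoint horizontal annuli inside $\{0<\varphi<1\}$. The link
\[
\ell_0\cup Q_1\cup\cdots\cup Q_k\cup\iota(Q_1)\cup\cdots\cup\iota(Q_k)
\]
is an unlink in $S^3$. Its total $\tb$ is $2k$, for any orientations of its components.

For each $j$ choose a Legendrian arc $\eta_j$ in $\{|\varphi|<1\}$ from $\ell_0$ to $Q_j$, meeting the link only at its endpoints and not tangent to it there. Since $\iota$ is free, we may assume by general position that the $2k$ arcs $\eta_j$ and $\iota(\eta_j)$ are disjoint. Perform a Legendrian band sum along each $\eta_j$, and the image of this operation along $\iota(\eta_j)$. This operation is the ambient surgery of \cite{DR16}. In a local front it replaces two facing cusps by two parallel strands, so it raises $\tb$ by one.

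The result is a knot $P\subset\{|\varphi|<1\}$, which we orient to be homologous to $\ell_0$. It has three properties:
\[
\tb(P)=4k,\qquad P\text{ is a ribbon knot in }S^3,\qquad \iota(P)=P\text{ as oriented knots}.
\]
We abbreviate $S_+^aS_-^b(P)$ to $P^{a,b}$.

\begin{lemma}\label{lem:cork}
If $a+b=4k-1$, then $Y(P^{a,b})$ is not divisible.
\end{lemma}

\begin{proof}
Write $Y(P^{a,b})=(Y,\xi)$. Since $\tb(P^{a,b})=1$, the manifold $Y$ is $0$-surgery on both components of $P\cup c\subset S^3$.

Let $\Gamma$ be the image of $P$ under the contactomorphism $\varphi\mapsto\varphi+2$. The knots $P$ and $\Gamma$ lie in solid tori $S^1\times D'$ and $S^1\times D''$, for disjoint disks $D',D''\subset D$. So $P\cup\Gamma$ is a split link in $S^3$, and its components bound disjoint slice disks $\Delta_P$ and $\Delta_\Gamma$ in $B^4$.

Remove a neighborhood of $\Delta_P$ from $B^4$, and attach a $0$-framed 2-handle along $c$. Call the result $B$. Then $\partial B=Y$, and $B$ is an integer homology ball because $P$ and $c$ have linking number $\pm1$. The Legendrian knot $\Gamma\subset Y$ bounds the disk $\Delta_\Gamma\subset B$, and its contact framing exceeds the framing of this disk by $4k$.

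Let $(Y_\Gamma,\xi_\Gamma)$ be the Legendrian surgery on $\Gamma$, a rational homology sphere, and let $A$ be the surgery cobordism. The core of the handle and $\Delta_\Gamma$ form a sphere of square $4k-1>0$ in $B\cup A$. Adding a trivial handle to this sphere gives a torus, and Lemma~\ref{lem:adjunction} shows that every spin$^c$ structure on the punctured $B\cup A$ induces the zero map. With $\ft$ the canonical spin$^c$ structure of $A$, we get
\[
F_B(c^+(\xi))=F_B\bigl(F_{A,\ft}(c^+(\xi_\Gamma))\bigr)=0.
\]
But $c^+(\xi)\neq 0$ by (F1), and $F_B$ is injective on $\T(-Y)$ by (F4). So $c^+(\xi)\notin\T(-Y)$.
\end{proof}

\subsubsection{Passing to the 3-sphere}

Let $\sigma=\ell_\pi$, and let $\sigma^{p,q}=S_+^pS_-^q(\sigma)$, with the stabilizations made close to $\sigma$. A 2-handle attached along $\sigma^{p,q}$ smoothly cancels the 1-handle of $S^1\times B^3$. So Legendrian surgery on $\sigma^{p,q}$ gives a fillable, hence standard, contact 3-sphere. We denote the image of $P^{a,b}$ by
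\[
\Lambda^{a,b}_{p,q}=S_+^aS_-^b(\Lambda^{0,0}_{p,q})\subset(S^3,\xi_{\std}).
\]
Write $S^3(\Lambda)$ for the Legendrian surgery on a knot $\Lambda\subset(S^3,\xi_{\std})$. Doing the two surgeries in the other order, we see that
\begin{equation}\label{eq:swap}
S^3(\Lambda^{a,b}_{p,q})\text{ is the Legendrian surgery on }\sigma^{p,q}\subset Y(P^{a,b}).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:floer}]
The involution $\iota$ takes $P^{a,b}$ to $P^{b,a}$. So $Y(P^{a,b})$ and $Y(P^{b,a})$ differ only by coorientation, and (1) follows from (F2). Property (2) follows from the forward implication of Proposition~\ref{prop:branch}.

By Lemma~\ref{lem:cork} we have $(2k-1,2k)\in N$, and so $(k,k)\in N$. By the reverse implication of Proposition~\ref{prop:branch}, if $(a,b)\in N$ then $(a+1,b)\in N$ or $(a,b+1)\in N$. So $N$ contains an infinite increasing lattice path starting at $(k,k)$. One coordinate is unbounded along this path, and the other is at least $k$. By (2), $N$ contains $\{k\}\times\N$ or $\N\times\{k\}$. By (1) it contains both, and (3) follows from (2).

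Finally, apply Lemma~\ref{lem:large} to the knot $\Lambda^{0,0}_{0,0}$ in the divisible manifold $(S^3,\xi_{\std})$. It shows that $S^3(\Lambda^{a,b}_{0,0})$ is divisible when $\min(a,b)$ is large. By \eqref{eq:swap} and (F1), $Y(P^{a,b})$ is then divisible too. This proves (4).
\end{proof}

\subsection{Symplectic embeddings of contractible domains}

\begin{proof}[Proof of Theorem~\ref{thm:embedding}]
Take $P$ from Theorem~\ref{thm:floer}, and let $\min(a,b)\leq k$. Then $Y(P^{a,b})$ is not divisible, while $(S^3,\xi_{\std})$ is. By (F3) there is no strong symplectic cobordism from the former to the latter. If a Liouville domain with contact boundary $Y(P^{a,b})$ embedded symplectically in $\R^4$, its complement in a large round ball would be such a cobordism.
\end{proof}

\subsection{Lagrangian concordance}

\begin{lemma}\label{lem:cobordism}
Suppose that there is an oriented Lagrangian concordance from $\Lambda_-$ to $\Lambda_+$, and let $u,v\geq 0$. If $S^3(S_+^uS_-^v(\Lambda_+))$ is divisible, then so is $S^3(S_+^uS_-^v(\Lambda_-))$.
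\end{lemma}

\begin{proof}
Lagrangian concordance is preserved when both ends are stabilized in the same way \cite{Ch,CNS}. So we may assume that $u=v=0$.

Identify the symplectization with $\R^4\setminus\{0\}$. Choose round balls $B_-\subset B_+$ such that the concordance is cylindrical outside a compact subset of the open shell between them. Let $X_+$ be $B_+$ with a Weinstein 2-handle attached along $\Lambda_+$. The core of this handle and the part of the concordance in the shell form a Lagrangian disk $\Delta$, which is attached to $B_-$ along $\Lambda_-$.

By the Lagrangian neighborhood theorem, any neighborhood of $B_-\cup\Delta$ contains a copy $X_-$ of $B_-$ with a thin Weinstein handle attached along $\Lambda_-$; see \cite[Section 2]{EGL}. The closure of $X_+\setminus X_-$ is a strong symplectic cobordism from $S^3(\Lambda_-)$ to $S^3(\Lambda_+)$, and (F3) applies.
\end{proof}

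\begin{lemma}\label{lem:classical}
The oriented knot type and Thurston--Bennequin number of $\Lambda^{a,b}_{p,q}$ depend only on $a+b$ and $p+q$. Its rotation number is
\[
\rot(\Lambda^{a,b}_{p,q})=\rot(\Lambda^{0,0}_{0,0})+(a-b)-(p-q).
\]
\end{lemma}

\begin{proof}
As an oriented smooth link with its contact framings, $P^{a,b}\cup\sigma^{p,q}$ depends only on $a+b$ and $p+q$. So the same is true of the oriented framed knot $\Lambda^{a,b}_{p,q}$, up to orientation-preserving diffeomorphism of $S^3$, and hence up to isotopy.

Let $X$ be $S^1\times B^3$ with Weinstein handles attached along $P^{a,b}$ and $\sigma^{p,q}$. The generator of $H_2(X)$ runs over these handles with multiplicities $1$ and $-1$. By \cite[Proposition 2.3]{Go}, $c_1(X)$ takes the value $\rot(P^{a,b})-\rot(\sigma^{p,q})$ on it, where the rotation numbers refer to a fixed trivialization of $\xi_0$. But $X$ is also a Weinstein 4-ball with one handle attached along $\Lambda^{a,b}_{p,q}$, so the same value is $\rot(\Lambda^{a,b}_{p,q})$.
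\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:concordance}]
Take $P$ and $N$ from Theorem~\ref{thm:floer}, with $k+n$ in place of $k$. By properties (2), (3) and (4), there is a largest integer $\alpha$ with $\{\alpha\}\times\N\subset N$, and $\alpha\geq k+n$. Choose $\beta$ with $(\alpha+1,\beta)\notin N$. By properties (1) and (2),
\begin{equation}\label{eq:threshold}
\begin{aligned}
&(\alpha,b)\text{ and }(b,\alpha)\text{ lie in }N &&\text{for all } b\geq 0,\\
&(a,b)\text{ and }(b,a)\text{ do not lie in }N &&\text{for all } a>\alpha \text{ and } b\geq\beta.
\end{aligned}
\end{equation}

Apply Lemma~\ref{lem:large} to $\sigma\subset Y(P^{a,b})$ for each of the finitely many pairs with $a,b\leq\alpha+\beta+n$. In view of \eqref{eq:swap}, we obtain an integer $R\geq 0$ such that, for all these pairs and all $p',q'\geq R$,
\begin{equation}\label{eq:transfer}
S^3(\Lambda^{a,b}_{p',q'})\text{ is divisible}\iff (a,b)\notin N.
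\end{equation}

Fix $p,q\geq R+n$. For $i=1,\ldots,n$ put
\[
a_i=\alpha-i,\qquad b_i=\alpha-(n+1-i),\qquad \Lambda_i=\Lambda^{a_i,b_i}_{p-i,\,q+i}.
\]
Since $a_i,b_i\geq k$, each $\Lambda_i$ is $k$-stabilized. By Lemma~\ref{lem:classical}, these knots have the same oriented knot type, $\tb$ and $\rot$. Increasing $q$ by one if necessary, we may assume that the common rotation number is nonzero. Oriented Lagrangian concordances preserve the rotation number \cite{Ch}, so any Lagrangian concordance between two of these knots respects their orientations.

Suppose that there is a Lagrangian concordance from $\Lambda_i$ to $\Lambda_j$ with $i>j$. Apply $S_+^iS_-^\beta$ to both knots. The superscripts of the negative and positive ends become
\[
(\alpha,\ b_i+\beta)\qquad\text{and}\qquad(\alpha+i-j,\ b_j+\beta),
\]
respectively. By \eqref{eq:threshold}, the first pair lies in $N$ and the second does not. By \eqref{eq:transfer}, surgery on the positive end is divisible and surgery on the negative end is not. This contradicts Lemma~\ref{lem:cobordism}.

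If $i<j$, apply $S_+^\beta S_-^{n+1-i}$ instead. The superscripts become $(a_i+\beta,\ \alpha)$ and $(a_j+\beta,\ \alpha+j-i)$, and we reach the same contradiction.
\end{proof}

\end{document}
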